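\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\Gamma}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Non-vanishing of the $\mathcal L$-invariant of the symmetric square of a modular form of odd weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $k\geq 3$ be odd and let $N$ be a positive integer. The number of newforms of weight $k$ and level dividing $Np$ which are Steinberg at $p$ grows linearly with $p$. We show that the number of those with vanishing $\Ll$-invariant stays bounded. If $N\leq 6$ there are none, for every $p$ outside an explicit finite set.\\
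Together with a formula of Rosso, this gives Benois' trivial zero conjecture, including the exact order of the zero, for twisted symmetric squares of almost all Steinberg forms of odd weight.\\
We also exhibit a level at which the $\Ll$-invariant is non-zero in every weight, odd or even.

\tableofcontents

\section{Introduction}
This paper deals with the non-vanishing assertion in the conjecture of Greenberg and Benois on trivial zeros. We first recall what the conjecture says. Let $p$ be an odd prime, and fix embeddings of $\Qb$ into $\mathbb C$ and into $\Qb_p$.

Let $V$ be the $p$-adic realization of a motive over $\Q$ which is critical at $s=0$ and semi-stable at $p$, and suppose $L(0,V)\neq 0$. To a regular submodule $D$ of $\mathbf D_{\mathrm{st}}(V)$ there should correspond a $p$-adic $L$-function $L_p(s,V,D)$. Its value at $0$ is the algebraic part $L(0,V)/\Omega$ multiplied by some Euler factors. Let $e$ be the number of these factors which are zero, and let $E^*(V,D)$ be the product of the others.

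\begin{conj}[\cite{Gr,Ben}]\label{conj}
The function $L_p(s,V,D)$ has a zero of order exactly $e$ at $s=0$. Its leading coefficient is
\[
\Ll(V,D)\,E^*(V,D)\,\frac{L(0,V)}{\Omega},
\]
where $\Ll(V,D)$ is the $\Ll$-invariant defined by Benois.
\end{conj}

The conjecture thus has two parts: a formula for the $e$-th derivative, and the assertion $\Ll(V,D)\neq 0$. Without the second, the formula might read $0=0$.

We now describe the case we consider. Let $N$ be prime to $p$, let $k\geq 2$, and let $\psi$ be a Dirichlet character modulo $N$ with $\psi(-1)=(-1)^k$. We denote by $\St_p(k,N,\psi)$ the set of normalized newforms of weight $k$, Nebentypus $\psi$ and level $Mp$, with $M\mid N$. These forms are Steinberg at $p$, up to an unramified twist. Each $f$ in $\St_p(k,N,\psi)$ has a Fontaine--Mazur invariant $\Ll(f)\in\Qb_p$. Up to sign, it is also the $\Ll$-invariant of the symmetric square of $f$ \cite{Ben2,Mok,Col}.

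For the symmetric square of such a form, the first part of the conjecture is the main result of Rosso \cite{Ros}. Formulae of this kind are now known in many other situations, see for example \cite{GS,Das,LR,BGW}.

Much less is known about the second part, which is left open in \cite{Ros}. If $f$ corresponds to an elliptic curve, then $\Ll(f)\neq 0$ because the Tate period is transcendental \cite{BDGP}. In higher weight no such argument is available, and the evidence is mainly numerical \cite{BP}. When $p$ and $N$ are fixed and $k\to\infty$, Bergdall and Pollack conjecture a distribution law for the valuations of the $\Ll(f)$. It has been proved by An for forms with suitably generic residual representation (see \cite[\S 1]{BP}), and it gives non-vanishing for a subset of density one of those forms.

Here we fix the weight and let the level vary, with no hypothesis on residual representations. Put $H_n=1+\frac12+\dots+\frac1n$ and $H_0=0$. For odd $k\geq 3$ put
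\[
h_k=H_{(k-3)/2}+H_{(k-1)/2}.
\]
This is a positive rational number; for instance $h_3=1$, $h_5=5/2$ and $h_7=10/3$. Let $n_p(N,\psi)$ be the number of eigenvalues of $T_p$ on $S_3(N,\psi)$ which are not $p$-adic units, counted with multiplicity. Our main theorem is the following.

\begin{theo}\label{main}
Let $k\geq 3$ be odd, and let $p\geq \max(5,k)$ be a prime which does not divide the numerator of $h_k$. For every $N$ prime to $p$ and every odd character $\psi$ modulo $N$,
\[
\#\{f\in \St_p(k,N,\psi)\ :\ \Ll(f)=0\}\ \leq\ 2\,n_p(N,\psi)\ \leq\ 2\dim S_3(N,\psi).
\]
\end{theo}

The last bound depends neither on $k$ nor on $p$, and it is often zero.

\begin{coro}\label{cor}
Fix an odd weight $k\geq 3$.
\begin{itemize}
\item[i)] If $N\leq 6$ and $p$ is as in Theorem \ref{main}, then $\Ll(f)\neq 0$ for every $f$ in $\St_p(k,N,\psi)$. This covers all $p\geq 5$ when $k=3$, and all $p\geq 7$ when $k=5$ or $7$.
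\item[ii)] Fix $N$ and $\psi$. As $p\to\infty$, the set $\St_p(k,N,\psi)$ has $\asymp p$ elements, and $\Ll(f)\neq 0$ for all but $O(1)$ of them.
\item[iii)] Fix an odd primitive character $\psi$. Consider the pairs $(f,p)$, where $f$ is a newform of weight $k$, Nebentypus $\psi$ and level at most $X$, and $f$ is Steinberg at the odd prime $p$. The proportion of these pairs for which the $p$-adic $\Ll$-invariant of $f$ vanishes is $O(1/\log\log X)$.
\end{itemize}
\end{coro}

A more elementary argument treats all weights at once, at one particular level.

\begin{theo}\label{fifteen}
Let $p=3$, and let $f$ be a newform of level $15$ and of any weight $k\geq 2$, whose Nebentypus has conductor $5$. Then $\Ll(f)\notin\Q_3$. In particular $\Ll(f)\neq 0$.
\end{theo}

For all the forms with non-zero $\Ll$-invariant provided by these results, we obtain in Theorem \ref{benois} both parts of Conjecture \ref{conj} for sufficiently ramified twists of the symmetric square.

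The proof of Theorem \ref{main} uses no transcendence theory. The equation $\Ll(f)=0$ leaves only two possibilities for the Galois representation of $f$ at $p$. For odd $k$ their reductions are irreducible, by Guerberoff--Park \cite{GP} and Chitrao--Ghate \cite{CG}, and they are twists of the reduction attached to a non-ordinary form of weight $3$. Counting all the forms with such a reduction would not be enough, because that count also involves forms of weight $p$. We bound instead the multiplicity of a single Banach representation of $\mathrm{GL}_2(\Q_p)$ in completed cohomology, and this is controlled by weight $3$ alone.

The idea of reading information on $\Ll(f)$ from the residual representation is due to Breuil and M\'ezard \cite{BM}. That of finding $\Ll(f)$ in completed cohomology is due to Breuil \cite{Br}. The unramified quadratic twist used for Theorem \ref{fifteen} also plays a role in \cite[\S 7]{BP}.

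We do not prove that $\Ll(f)$ is never zero. In odd weight a bounded number of possible exceptions remains at each level. In even weight, and in particular in weight $2$, we prove nothing beyond Theorem \ref{fifteen}; the obstacle is explained in Section \ref{even}.

\section{Semi-stable representations}
In this section we recall the definition of $\Ll(f)$ and describe what its vanishing implies modulo $p$.

We write $E$ for a finite extension of $\Q_p$, which we enlarge when necessary. Its ring of integers is $\oo$, with uniformizer $\pi$ and residue field $\F$. We write $\chi$ for the cyclotomic character, $\omega$ for its reduction, $\omega_2$ for a fundamental character of level two of the inertia group $I_p$, and $\eta$ for the unramified quadratic character of $G_{\Q_p}$. A bar over a Galois representation denotes its semisimplified reduction.

\subsection{The $\Ll$-invariant}
Fix a square root $\varpi$ of $p$. For $k\geq 2$ and $\Ll\in E$, let $D_{k,\Ll}$ be the filtered $(\varphi,N)$-module with basis $e_1,e_2$ and
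\[
\varphi e_1=\varpi^{k}e_1,\qquad \varphi e_2=\varpi^{k-2}e_2,\qquad Ne_1=e_2,\qquad Ne_2=0.
\]
Its filtration has jumps at $0$ and $k-1$, and $\mathrm{Fil}^{k-1}=E(e_1+\Ll e_2)$. This module is admissible. Let $V_{k,\Ll}$ be the representation of $G_{\Q_p}$ such that $\mathbf D_{\mathrm{st}}(V_{k,\Ll}^\vee)=D_{k,\Ll}$. Its determinant is $\chi^{k-1}$.

Let $f$ be in $\St_p(k,N,\psi)$, and let $\rho_f$ be its $p$-adic Galois representation, with determinant $\psi\chi^{k-1}$. By Saito's theorem \cite{Sa}, $\rho_f$ is semi-stable and not crystalline at $p$, with Frobenius eigenvalues $a_p(f)$ and $p\,a_p(f)$. Moreover $a_p(f)^2=\psi(p)p^{k-2}$. Hence
\begin{equation}\label{local}
\rho_f|_{G_{\Q_p}}\cong V_{k,\Ll(f)}\otimes\mu_f,\qquad \mu_f \text{ unramified},\quad \mu_f^2=\psi|_{G_{\Q_p}},
\end{equation}
and this defines $\Ll(f)$. Some authors use the opposite sign, which changes none of our results. Twisting $f$ by a character of conductor prime to $p$ only changes $\mu_f$.

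\begin{lemma}\label{two}
As $f$ runs over the forms of $\St_p(k,N,\psi)$ with $\Ll(f)=0$, the representations $\rho_f|_{G_{\Q_p}}$ fall into at most two isomorphism classes. Both are unramified twists of $V_{k,0}$.
\end{lemma}
\begin{proof}
The character $\psi|_{G_{\Q_p}}$ has exactly two unramified square roots.
\end{proof}

\subsection{Reduction modulo $p$}
The following is the case $i=(k-1)/2$ of the first alternative in \cite[Theorem 1.1]{CG}. For $k\leq p-2$ it goes back to \cite[Theorem 5.0.5]{GP}.

\begin{theo}\label{CG}
Let $p\geq 5$, and let $k$ be odd with $3\leq k\leq p$. If $-\frac12<v_p(\Ll-h_k)<\frac12$, then
\[
\overline V_{k,\Ll}\cong \mathrm{ind}\bigl(\omega_2^{\,k-1+(p-1)(k-3)/2}\bigr).
\]
\end{theo}

We say that a two-dimensional representation $V$ of $G_{\Q_p}$ is \emph{residually of weight three} if, for some integer $m$,
\[
\overline V|_{I_p}\cong \omega^m\otimes(\omega_2^{2}\oplus\omega_2^{2p}).
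\]
In this case $\overline V$ is absolutely irreducible, because $p+1\nmid 2$. The property is preserved by unramified twists. It is also preserved by duality, since $V^\vee\cong V\otimes(\det V)^{-1}$.

\begin{coro}\label{three}
Under the hypotheses of Theorem \ref{main}, $V_{k,0}$ is residually of weight three.
\end{coro}
\begin{proof}
The denominator of $h_k$ is prime to $p$, since $p\geq k$. So $v_p(h_k)=0$, and Theorem \ref{CG} applies to $\Ll=0$. With $m=(k-3)/2$ we have
\[
k-1+(p-1)m=2+(p+1)m,
\]
and $\omega_2^{p+1}=\omega$.
\end{proof}

\subsection{Fields of definition}
The next statement is less precise, but it holds in every weight.

\begin{prop}\label{rational}
Let $\Ll\in\Q_p$, and suppose that $\overline V_{k,\Ll}=\chi_1\oplus\chi_2$ over $\overline\F_p$.
\begin{itemize}
\item[i)] If $k$ is even, then $\chi_1$ and $\chi_2$ take values in $\F_p^\times$.
\item[ii)] If $k$ is odd, then $\chi_2=\eta\chi_1$.
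\end{itemize}
\end{prop}
\begin{proof}
Suppose that $k$ is even. Then $D_{k,\Ll}$, and hence $V_{k,\Ll}$, has a model over $\Q_p$. The pair $\{\chi_1,\chi_2\}$ is therefore stable under $\mathrm{Gal}(\overline\F_p/\F_p)$. Write $\chi_i|_{I_p}=\omega^{a_i}$. We have $a_1+a_2\equiv k-1\pmod{p-1}$, with $k-1$ odd and $p-1$ even, so $\omega^{a_1}\neq\omega^{a_2}$. As $\omega$ takes values in $\F_p^\times$, the two characters cannot be exchanged. Each of them is thus fixed.

Suppose that $k$ is odd. Then $V=V_{k,\Ll}$ has a model over $\Q_p(\varpi)$. Let $\tau$ be the automorphism $\varpi\mapsto-\varpi$ of this field. Applying $\tau$ to $D_{k,\Ll}$ replaces $\varphi$ by $-\varphi$ and changes nothing else, so $V^\tau\cong V\otimes\eta$. But $\tau$ acts trivially on the residue field, so $V$ and $V^\tau$ have the same reduction. It follows that $\{\chi_1,\chi_2\}=\{\eta\chi_1,\eta\chi_2\}$. Since $p$ is odd, $\eta\chi_1\neq\chi_1$.
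\end{proof}

\section{Multiplicities in completed cohomology}
The purpose of this section is to prove the following estimate. Throughout, $p\geq 5$ and $\psi$ is an odd character modulo $N$.

\begin{prop}\label{mult}
Let $V$ be a two-dimensional representation of $G_{\Q_p}$ which is residually of weight three. There are at most $n_p(N,\psi)$ forms $f$ in $\St_p(k,N,\psi)$ with $\rho_f|_{G_{\Q_p}}\cong V$.
\end{prop}

The proof is given at the end of the section.

\subsection{The $p$-adic Langlands correspondence}
Put $G=\mathrm{GL}_2(\Q_p)$ and $K=\mathrm{GL}_2(\Z_p)$. Let $Y_n$ be the open modular curve over $\Q$ with $\G_1(N)$-structure and full level $p^n$ structure. We regard $Y_0$ as a stack. Define
\[
\mathcal H^i(\oo/\pi^s)=\varinjlim_n H^i_{\text{\'et}}(Y_{n,\Qb},\oo/\pi^s),\qquad
\widehat H=\varprojlim_s\mathcal H^1(\oo/\pi^s).
\]
These modules carry commuting actions of $G_\Q$, of $G$ and of the diamond operators $(\Z/N\Z)^\times$. Since the curves $Y_n$ are affine for $n\geq1$, the module $\widehat H$ is torsion-free and $\pi$-adically complete, and $\widehat H/\pi\widehat H=\mathcal H^1(\F)$.

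We normalize the actions so that a cuspidal eigenform $g$ contributes $\rho_g^\vee$ to cohomology, with the diamond operators acting through the Nebentypus of $g$. A superscript $\psi$ denotes the submodule on which they act through $\psi$.

The $p$-adic local Langlands correspondence attaches to a two-dimensional representation $V$ of $G_{\Q_p}$ a unitary Banach representation $B(V)$ of $G$. We use the normalization of \cite{Em}. The other usual normalizations differ from it by twists, which do not affect the next statement.

\begin{theo}[Berger \cite{Ber}, Breuil \cite{Br03}]\label{berger}
Suppose that $V$ is residually of weight three, and let $B^\circ$ be a $G$-stable open bounded lattice in $B(V)$. Then $B^\circ/\pi B^\circ$ is an irreducible smooth representation of $G$. For some integer $a$, it contains the representation $\sigma=\F^2\otimes\det^a$ of $K$.
\end{theo}

Indeed, by \cite{Ber} the correspondence is compatible with reduction modulo $p$. So $B^\circ/\pi B^\circ$ is a twist of the supersingular representation $\pi(1,0,1)$. This representation is irreducible by \cite{Br03}, and it contains $\Sym^1\F^2$ by construction.

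We also need local-global compatibility, in the following weak form. It is contained in \cite[Theorem 1.2.1]{Em}. For Steinberg forms, see also the earlier work \cite{Br}.

\begin{theo}[Breuil, Emerton]\label{emerton}
Let $f$ be in $\St_p(k,N,\psi)$, and suppose that $\overline\rho_f|_{G_{\Q_p}}$ is absolutely irreducible. Then there is a non-zero continuous $G_\Q\times G$-equivariant map
\[
\rho_f^\vee\otimes_E B(\rho_f^\vee|_{G_{\Q_p}})\longrightarrow \widehat H^\psi\otimes_\oo E .
\]
\end{theo}

\subsection{Comparison with weight three}
For a finite-dimensional $\F$-representation $M$ of $G_{\Q_p}$, let $\nu(M)$ be the number of its Jordan--H\"older factors which are absolutely irreducible of dimension two, counted with multiplicity.

\begin{lemma}\label{weight3}
Let $\sigma=\F^2\otimes\det^a$. The space $\Hom_K(\sigma,\mathcal H^1(\F))^\psi$ is finite-dimensional, and
\[
\nu\bigl(\Hom_K(\sigma,\mathcal H^1(\F))^\psi\bigr)\leq n_p(N,\psi).
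\]
\end{lemma}
\begin{proof}
For $A=\F$, $\oo$ or $E$, let $\V_A$ be the relative $H^1$ of the universal elliptic curve over $Y_0$, with coefficients in $A$. The local system on $Y_0$ attached to $\sigma^\vee$ is a Tate twist $\V_\F(b)$. We have the Hochschild--Serre spectral sequence
\[
H^i\bigl(K,\sigma^\vee\otimes\mathcal H^j(\F)\bigr)\Longrightarrow H^{i+j}_{\text{\'et}}\bigl(Y_{0,\Qb},\V_\F(b)\bigr).
\]
The group $K$ permutes the geometric components of the tower transitively, with stabilizer $\mathrm{SL}_2(\Z_p)$. By Shapiro's lemma,
\[
H^i\bigl(K,\sigma^\vee\otimes\mathcal H^0(\F)\bigr)=H^i\bigl(\mathrm{SL}_2(\Z_p),\sigma^\vee\bigr).
\]
These groups vanish for all $i$, because the central element $-1$ acts on $\sigma^\vee$ by $-1$. Setting $M_A=H^1_{\text{\'et}}(Y_{0,\Qb},\V_A)^\psi$, we obtain a Galois-equivariant isomorphism
\[
\Hom_K(\sigma,\mathcal H^1(\F))^\psi\cong M_\F(b).
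\]

We claim that $M_\oo$ is torsion-free and that $M_\oo/\pi M_\oo=M_\F$. This needs an argument, since $p$ may divide the order of $(\Z/N\Z)^\times$.

The group $\G_1(N)$ surjects onto $\mathrm{SL}_2(\F_p)$, so it fixes no non-zero vector of $A^2$. Comparison with Betti cohomology and the inflation-restriction sequence then give
\[
M_A=H^1\bigl(\G_0(N),A^2\otimes\psi^{\pm1}\bigr),
\]
where the sign depends only on the normalizations. The image of $\G_0(N)$ in $\mathrm{PSL}_2(\Z)$ is a free product of cyclic groups of order $2$, $3$ or $\infty$. As $p\geq5$, the group $H^2(\G_0(N),\oo^2\otimes\psi^{\pm1})$ vanishes. We have just seen that $H^0(\G_0(N),\F^2\otimes\psi^{\pm1})$ vanishes too. The claim follows from the long exact sequence attached to multiplication by $\pi$.

Consequently, the Jordan--H\"older factors of $M_\F$ are those of the reduction of $M_E$. By Eichler--Shimura and Deligne, the semisimplification of $M_E$ is the sum of some characters, coming from the cusps, and of the representations $\rho_g^\vee$. Here $g$ runs over a basis of $S_3(N,\psi)$ consisting of eigenvectors for the $T_\ell$ with $\ell\nmid N$.

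If $a_p(g)$ is a unit, then $\rho_g|_{G_{\Q_p}}$ is reducible \cite[Theorem 2]{Wi}, and $g$ contributes nothing to $\nu(M_\F)$. There are $n_p(N,\psi)$ other forms $g$, and each contributes at most $1$. Finally, a Tate twist does not change $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mult}]
Let $f_1,\dots,f_r$ be distinct forms in $\St_p(k,N,\psi)$ with $\rho_{f_i}|_{G_{\Q_p}}\cong V$. Put $B=B(V^\vee)$, and choose $B^\circ$ and $\sigma$ as in Theorem \ref{berger}.

By Theorem \ref{emerton}, each $\rho_{f_i}^\vee$ admits a non-zero $G_\Q$-equivariant map to the same space
\[
\Hom_G^{\mathrm{cont}}(B,\widehat H^\psi\otimes E).
\]
The $\rho_{f_i}$ are absolutely irreducible, and they are pairwise non-isomorphic by strong multiplicity one. This space therefore contains a Galois subrepresentation
\[
W\cong\rho_{f_1}^\vee\oplus\dots\oplus\rho_{f_r}^\vee .
\]

Let $W^\circ$ be the set of $w$ in $W$ such that $w(B^\circ)\subset\widehat H$. It spans $W$, because continuous maps are bounded. It contains no $E$-line, because $\widehat H$ is $\pi$-adically separated. So $W^\circ$ is a Galois-stable lattice in $W$.

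If $w\in W^\circ$ maps $B^\circ$ into $\pi\widehat H$, then $\pi^{-1}w\in W^\circ$. Hence the first of the two Galois-equivariant maps
\[
W^\circ/\pi W^\circ\longrightarrow\Hom_G\bigl(B^\circ/\pi B^\circ,\mathcal H^1(\F)\bigr)^\psi\longrightarrow\Hom_K\bigl(\sigma,\mathcal H^1(\F)\bigr)^\psi
\]
is injective. The second is restriction to $\sigma$. It is injective because $B^\circ/\pi B^\circ$ is irreducible, hence generated by $\sigma$.

As a representation of $G_{\Q_p}$, the space $W^\circ/\pi W^\circ$ has $r$ Jordan--H\"older factors, each isomorphic to $\overline V^{\,\vee}$. So $\nu(W^\circ/\pi W^\circ)=r$, and Lemma \ref{weight3} gives $r\leq n_p(N,\psi)$.
\end{proof}

\section{Non-vanishing and Benois' conjecture}
We can now prove the main theorem and its consequences.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{two}, the forms with $\Ll(f)=0$ give rise to at most two representations of $G_{\Q_p}$. By Corollary \ref{three}, both are residually of weight three. By Proposition \ref{mult}, each comes from at most $n_p(N,\psi)$ forms.
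\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part i) follows from the equality $S_3(\G_1(N))=0$ for $N\leq6$ and from the values of $h_3$, $h_5$ and $h_7$.

For the other parts, let $\iota(M)$ be the index of $\G_0(M)$ in $\mathrm{SL}_2(\Z)$, and let $t(M)$ be the number of primes dividing $M$. Fix $k$, a level $C$ and an odd character $\psi$ modulo $C$. For $m$ squarefree and prime to $C$, the dimension formula \cite{CO} gives
\begin{equation}\label{dim}
\dim S_k(Cm,\psi)=\frac{k-1}{12}\,\iota(C)\prod_{q\mid m}(q+1)+O(2^{t(m)}).
\end{equation}

Taking $C=N$ and $m=p$, we see that the $p$-new subspace of $S_k(Np,\psi)$ has dimension $\asymp p$. Each element of $\St_p(k,N,\psi)$ contributes to this dimension at least $1$, and at most the number of divisors of $N$. Together with Theorem \ref{main}, this proves ii).

For iii), let $C$ be the conductor of $\psi$. Removing the oldforms from \eqref{dim}, the number of newforms of exact level $Cm$ is
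\[
\sum_{d\mid m}(-2)^{t(m/d)}\dim S_k(Cd,\psi)=\frac{k-1}{12}\,\iota(C)\prod_{q\mid m}(q-1)+O(4^{t(m)}).
\]
Each of them is Steinberg at every prime dividing $m$. A positive proportion of the integers $m\leq X/C$ are squarefree, prime to $C$, and satisfy $\prod_{q\mid m}(q-1)\gg X$. Almost all of these have $t(m)\gg\log\log X$, by the Hardy--Ramanujan theorem. So the number of pairs $(f,p)$ is $\gg X^2\log\log X$.

It remains to bound the number of pairs with vanishing $\Ll$-invariant. For a fixed weight $w$ we have $\dim S_w(M,\psi)\ll\iota(M)$, and $\sum_{M\leq Y}\iota(M)\ll Y^2$. The finitely many primes excluded from Theorem \ref{main} therefore account for $O(X^2)$ pairs. By that theorem, the other primes account for at most
\[
\sum_p\ \sum_{\substack{N\leq X/p\\ C\mid N}}2\dim S_3(N,\psi)\ \ll\ \sum_p\frac{X^2}{p^2}\ \ll\ X^2 . \qedhere
\]
\end{proof}

We turn to $p$-adic $L$-functions. Let $f$ be in $\St_p(k,N,\psi)$, and assume that $\psi(p)=1$. This can always be arranged, without changing $\Ll(f)$, by twisting $f$ by a character of conductor prime to $p$ and enlarging $N$.

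Let $\xi$ be a Dirichlet character of conductor prime to $p$, with $\xi(-1)=(-1)^k$ and $\xi(p)=1$. We write $L^{\mathrm{imp}}(s,\Sym^2f,\xi^{-1})$ for the imprimitive symmetric square $L$-function used in \cite{Ros}. We write $L_p(s,\Sym^2f,\xi)$ for the branch of the $p$-adic $L$-function of \cite{Ros} which corresponds to this complex function at $s=k-1$.

This branch has one trivial zero at $s=k-1$. Rosso's formula \cite[\S 5]{Ros} expresses the derivative there in terms of the logarithmic derivative of the $U_p$-eigenvalue along the eigencurve. By \cite{Col}, the latter is $\pm\frac12\Ll(f)$. The formula thus reads
\begin{equation}\label{rosso}
\frac{d}{ds}L_p(s,\Sym^2f,\xi)\Big|_{s=k-1}=\Ll(f)\,\frac{L^{\mathrm{imp}}(k-1,\Sym^2f,\xi^{-1})}{\Omega(f,\xi)},
\end{equation}
where $\Omega(f,\xi)$ is an explicit non-zero period.

\begin{theo}\label{benois}
Suppose that $f$ is, up to a twist unramified at $p$, one of the forms of Corollary \ref{cor} i) or Theorem \ref{fifteen}, or more generally any form outside the exceptional set of Theorem \ref{main}. Suppose that $\xi$ is sufficiently ramified at every prime dividing $2N$. Then the zero of $L_p(s,\Sym^2f,\xi)$ at $s=k-1$ is simple, and both parts of Conjecture \ref{conj} hold for it.
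\end{theo}
\begin{proof}
For such $\xi$, the Euler factors at the primes dividing $2N$ are trivial for both the primitive and the imprimitive $L$-function. So the two functions coincide, and \eqref{rosso} is the formula predicted by the conjecture \cite[\S 5]{Ros}.

The point $s=k-1$ is critical. The functional equation relates it to $s=k$, which lies on the edge of the region of absolute convergence. The value there is non-zero, by Gelbart--Jacquet \cite{GJ} and Jacquet--Shalika \cite{JS}. Since $\Ll(f)\neq0$, the right-hand side of \eqref{rosso} is non-zero.
\end{proof}

\section{Forms of arbitrary weight}\label{even}
We first explain why Theorem \ref{main} is restricted to odd weights. Let $k\geq4$ be even and let $p$ be large. By \cite{BM}, the reduction of $V_{k,0}$ is then reducible, with inertial characters $\omega^{k/2}$ and $\omega^{k/2-1}$. The reduction of $B(V_{k,0})$ has one constituent which is detected in weight $2$, and another which is detected in weight $p-1$. The space of forms of weight $p-1$ grows with $p$, so our argument gives no bound independent of $p$.

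At a level where every residual representation is reducible, Proposition \ref{rational} can nevertheless be applied in all weights.

\begin{proof}[Proof of Theorem \ref{fifteen}]
The Nebentypus $\psi$ has order $2$ if $k$ is even, and order $4$ if $k$ is odd. We may thus identify it with its reduction modulo $3$. Since $3$ generates $(\Z/5\Z)^\times$, we have
\begin{equation}\label{psi3}
\psi(3)=-1\ \text{ if $k$ is even},\qquad \psi(3)^2=-1\ \text{ if $k$ is odd}.
\end{equation}

We first show that $\overline\rho_f$ is reducible. Suppose it is not. Its system of Hecke eigenvalues occurs in
\[
H^1\bigl(\G_1(5)\cap\G_0(3),\Sym^{k-2}\overline\F_3^{\,2}\bigr).
\]
By Shapiro's lemma and d\'evissage, as in \cite{AS}, a twist of this system by a power of $\omega$ occurs in $H^1(\G_1(5),\Sym^r\overline\F_3^{\,2})$ for some $r\leq2$. The group $\G_1(5)$ is free, so the twisted system lifts to an eigenform of weight $r+2\leq4$ on $\G_1(5)$. This form is cuspidal, because $\overline\rho_f$ is irreducible.

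The only cusp forms of weight $2$, $3$ or $4$ on $\G_1(5)$ are the multiples of the newform of weight $4$ and trivial Nebentypus. Hence $\det\overline\rho_f=\psi\omega^{k-1}$ is unramified at $5$, which is false.

So $\overline\rho_f=\theta_1\oplus\theta_2$, with characters $\theta_i$ unramified outside $15$. The level of $f$ and the conductor of $\psi$ are both exactly divisible by $5$. The inertia group at $5$ therefore acts through $1\oplus\psi$, and we may assume that $\theta_1$ is unramified at $5$. Then $\theta_1$ is a power of $\omega$, so $\theta_1^2=1$ and
\[
\theta_2/\theta_1=\theta_1\theta_2=\psi\omega^{k-1}.
\]

Suppose now that $\Ll(f)\in\Q_3$. By \eqref{local} we have $\overline V_{k,\Ll(f)}=\chi_1\oplus\chi_2$, where, as characters of $G_{\Q_3}$,
\[
\chi_2/\chi_1=\psi\omega^{k-1},\qquad \chi_1\chi_2=\omega^{k-1}.
\]
If $k$ is even, Proposition \ref{rational} i) gives $\chi_1^2=1$. Hence $\chi_2/\chi_1=\omega^{k-1}$ and $\psi(3)=1$. If $k$ is odd, then $\omega^{k-1}=1$, and Proposition \ref{rational} ii) gives $\psi(3)=-1$. Both conclusions contradict \eqref{psi3}.
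\end{proof}

\end{document}
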